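# Singular steady flows of non-Newtonian fluids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Uhlenbeck's everywhere regularity theorem fails for the nonlinear Stokes system. In every dimension $n\ge4$ there is a smooth, uniformly elliptic viscosity law, depending only on the modulus of the strain rate, that admits a flow with discontinuous strain rate and unbounded pressure. For general smooth convex potentials of $p$-growth we construct flows with unbounded strain rate, for every $1<p<\infty$ and every $n\ge3$. This range of dimensions is sharp. We also obtain a non-Lipschitz minimizer $\mathbb R^3\to\mathbb R^3$ of a smooth uniformly convex integral.

## 1. Introduction

Write $Du=\frac12(\nabla u+\nabla u^T)$ and consider
$$\operatorname{div}\mathcal A(Du)=\nabla\pi,\qquad \operatorname{div}u=0,\tag{1}$$
where $\mathcal A=\nabla F$ and $F$ is convex. Weak solutions are the local minimizers of $\int F(Du)$ among divergence-free fields. The main example is the generalized Newtonian law
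$$\mathcal A(\xi)=\varphi'(|\xi|)\,\xi/|\xi| .\tag{2}$$

### Previous results

For the system with the full gradient and no pressure, the radial structure (2) gives $C^{1,\alpha}$ regularity in all dimensions. This is Uhlenbeck's theorem [U], extended to general $\varphi$ in [DSV].

For (1) in the plane, $C^{1,\alpha}$ regularity is due to Kaplický, Málek and Stará [KMS] and to Diening, Kaplický and Schwarzacher [DKS]. Ma, Zhang and Zhou [MZZ] give pointwise potential estimates for $Du$ and $\pi$ in the plane. For $n\ge3$, partial regularity [FS] and $Du\in L^{np/(n-2)}_{\rm loc}$ [DK] are known. Two questions have remained open for $n\ge3$.

* **Is $Du$ continuous?** This is posed in [DKS, §3.3] for a class that includes (2). It is recorded as open in [CGPS]; see also [BD].
* **Is $u$ Lipschitz under the standard $p$-growth conditions?** This is posed in [MZZ], where it is the obstacle to gradient potential estimates in higher dimensions.

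Singular minimizers of unconstrained convex integrals were found by Nečas [N]. Šverák and Yan [SY] gave non-Lipschitz examples $\mathbb R^3\to\mathbb R^5$ and $\mathbb R^4\to\mathbb R^3$. Mooney and Savin [MS] gave a Lipschitz singular example $\mathbb R^3\to\mathbb R^2$. Such maps $v$ can be read as antiplane flows $(0,v(x))$, but this requires $n\ge5$ and a non-radial integrand. The three-dimensional Stokes-type example in [HLS] is linear with discontinuous coefficients.

### New results

**Theorem A.** Let $n\ge4$, $1<p<\infty$ and $\lambda\in\{0,1\}$. There is $\varphi\in C^\infty(0,\infty)$ with $\varphi''>0$ and
$$\varphi'(t)=(\lambda+t^2)^{(p-2)/2}\,t\quad\text{outside a compact subset of }(0,\infty),$$
such that (1)–(2) has a weak solution on $\mathbb R^n$ with $u$ Lipschitz, $|Du|$ discontinuous at $0$, and $\pi$ unbounded near $0$.

For $n=4$, the field $u$ is one-homogeneous and smooth off the origin, $|Du|$ is positive and nonconstant, and $\pi=\log|x|+\pi_0(x/|x|)$.

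**Theorem B.** Let $n\ge3$ and $1<p<\infty$. There are $\alpha>0$ and a smooth even function $F:\mathbb R^{n\times n}\to\mathbb R$ with
$$\nabla^2F(\xi)\simeq(1+|\xi|^2)^{(p-2)/2}\,\mathrm{Id},$$
such that (1) has a weak solution $(u,\pi)\in W^{1,p}(B_1)\times L^{p'}(B_1)$ with
$$|Du(x)|\simeq|(x_1,x_2,x_3)|^{-\alpha}.$$

Thus both questions have negative answers. The planar estimates of [DKS] and [MZZ], for the classes of laws considered there, extend to no dimension $n\ge3$.

**Theorem C.** There is a smooth $f:\mathbb R^{3\times3}\to\mathbb R$ with $\nabla^2f\simeq\mathrm{Id}$ such that $\int_{B_1}f(\nabla u)$ has a local minimizer $u:B_1\subset\mathbb R^3\to\mathbb R^3$ with $|Du|\simeq|x|^{-\alpha}$ for some $\alpha>0$. The same map locally minimizes a smooth uniformly convex integral of $Du$, with no divergence constraint.

We do not settle the exact power law $\varphi(t)=t^p/p$, or radial laws in dimension three. The potential in Theorem B is anisotropic. Theorem A does show that a regularity proof for the power law in dimensions $n\ge4$ must use more than radial structure and $\varphi''\simeq t^{p-2}$.

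### Method

As in [N, SY, MS], we build a homogeneous solution and read the constitutive law off it. Our flow perturbs a uniform extension by a thin cone of low viscosity around the axis, sustained by a logarithmic pressure. Given the velocity, the viscosity solves a first-order linear ODE. At the edge of the cone this ODE has a node, so its solutions on the two sides match automatically. For Theorem B we then lower the degree of homogeneity below one, as in [SY], here by a Fredholm argument.

Throughout, $r=|x|$. Other notation is local to each section, except that Section 5 continues Section 4.

## 2. Three tools

**The pressure.** Let $n\ge3$. Let $S$ be a smooth zero-homogeneous symmetric tensor field on $\mathbb R^n\setminus\{0\}$, equivariant under the orthogonal maps fixing $e_n$. Suppose that
$$x\cdot\operatorname{div}S=c\tag{3}$$
is constant. Then $\operatorname{div}S-cx/r^2$ is a $(-1)$-homogeneous axisymmetric field directed along meridians. It is therefore the gradient of a smooth zero-homogeneous function $\pi_0$, and
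$$\operatorname{div}S=\nabla(c\log r+\pi_0).$$
A cutoff argument shows that this holds in distributions across the origin.

**Lemma 1.** Let $a,Y\in C^\infty[s_0,s_1]$ with $Y>0$ and $Y'>0$, and let $c>0$. Consider
$$a\mu'+Y\mu=c.$$

1. If $a(\bar s)=0<a'(\bar s)$, there is a smooth solution near $\bar s$. It satisfies $\mu(\bar s)=c/Y(\bar s)$ and $\mu'(\bar s)<0$.
2. The inequality $\mu'<0$ propagates to the right where $a>0$, and to the left where $a<0$.
3. Suppose $a>0$ on $[s_0,s_*)$, $a<0$ on $(s_*,s_1)$, and $a(s_1)=0<a'(s_1)$. For each initial value $\mu(s_0)>c/Y(s_0)$ there is a positive continuous function $\mu$ on $[s_0,s_1]$ which, off $s_*$, is a smooth solution with $\mu'<0$.

*Proof.* (1) Take $\bar s=0$. An integrating factor is $|s|^\nu\ell(s)$, where $\nu=Y(0)/a'(0)>0$ and $\ell$ is smooth and positive. Hence
$$\mu(s)=\frac c{\ell(s)}\int_0^1\sigma^{\nu-1}\frac{\sigma s\,\ell(\sigma s)}{a(\sigma s)}\,d\sigma$$
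is a smooth solution. The sign of $\mu'(0)$ follows from $a\mu''+(a'+Y)\mu'=-Y'\mu$.

(2) At a zero of $\mu'$ we have $\mu=c/Y>0$, so $a\mu''<0$. This excludes a first zero in the stated direction.

(3) Solve forward from $s_0$, and backward from $s_1$ using (1). By (2), both pieces are decreasing. We have $\mu>c/Y$ on the left and $0<\mu<c/Y$ on the right, so both pieces have finite limits at $s_*$. Since $\mu'=(c-Y\mu)/a$ is integrable and $1/a$ is not, both limits equal $c/Y(s_*)$. ∎

The next lemma removes the possible loss of smoothness at $s_*$.

**Lemma 2.** Let $a[k]$ and $b[k]$ be affine differential expressions of orders $m\ge1$ and at most $m$, with smooth coefficients on an open interval $I$. Assume that the leading coefficient of $a$ never vanishes. Let $k\in C^\infty(I)$, and let $\mu>0$ be continuous on $I$. Suppose that, off a point $s_*\in I$, $\mu$ is smooth, $\mu'<0$, and
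$$(\mu\,a[k])'+\mu\,b[k]=c.\tag{4}$$
Suppose also that $a[k]$ vanishes exactly at $s_*$, and that $a[k]'(s_*)<0<b[k](s_*)$.

Then (4) has smooth solutions $(k_j,\mu_j)$, equal to $(k,\mu)$ outside a fixed compact subset of $I$, such that $\mu_j'<0$, $\mu_j\to\mu$ uniformly, and $k_j\to k$ in $C^{m+1}$.

*Proof.* Take $s_*=0$. By (4), $s\mu'$ has a limit at $0$. The limit is zero because $\mu$ is bounded. Since $1/|s|$ is not integrable, there are smooth functions $\tilde\mu_j$, equal to $\mu$ for $|s|\ge1/j$, with
$$0<-\tilde\mu_j'\le-\mu'+\frac1{j|s|}.$$
Thus $\tilde\mu_j\to\mu$ and $s\tilde\mu_j'\to s\mu'$ uniformly.

For given $\mu$, equation (4) is a linear first-order system for $(k,\dots,k^{(m-1)},\mu a[k])$, with coefficients continuous on $I$. Solve it for $\tilde\mu_j$, with the same data at $0$. The solutions $\tilde k_j$ are smooth, $\tilde k_j\to k$ in $C^m_{\rm loc}$, and $\tilde\mu_ja[\tilde k_j]\to\mu a[k]$ in $C^1_{\rm loc}$. These last functions vanish at $0$, so $a[\tilde k_j]/s$ converges locally uniformly. Equation (4) now gives $\tilde k_j\to k$ in $C^{m+1}_{\rm loc}$.

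We reconnect to $(k,\mu)$ on $I_+=I\cap(0,\infty)$; the other side is identical. Let $L$ be the linearization of (4) in $k$, and put $\Lambda=\exp\int b[k]/a[k]$ on $I_+$. We claim that $\int\Lambda\,L\chi\ne0$ for some $\chi\in C_c^\infty(I_+)$.

By variation of constants, a test function on $I_+$ has the form $L\chi$ exactly when it is orthogonal to $m+1$ fixed functions that are continuous on all of $I$. If the claim failed, $\Lambda$ would be a linear combination of these functions. This is impossible, because $\Lambda\simeq s^{b[k](0)/a[k]'(0)}$ is unbounded at $0$.

Choose $[s_1,s_2]\subset I_+$ with $\operatorname{supp}\chi$ in its interior. Choose a cutoff $\vartheta$ equal to $1$ near $s_1$ and to $0$ near $s_2$. On this interval set
$$k_j=k+\vartheta(\tilde k_j-k)+\lambda_j\chi,$$
and solve (4) for $\mu_j$ with $\mu_j(s_1)=\mu(s_1)$. At the original solution, the derivative of $\mu_j(s_2)$ with respect to $\lambda_j$ is a nonzero multiple of $\int\Lambda L\chi$. The implicit function theorem gives $\lambda_j\to0$ such that $\mu_j(s_2)=\mu(s_2)$. By ODE uniqueness, $\mu_j=\mu$ near both endpoints. Finally, $\mu_j\to\mu$ in $C^1[s_1,s_2]$, so $\mu_j'<0$ for large $j$. ∎

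## 3. Proof of Theorem A

It suffices to take $n=4$, since we may add variables and zero velocity components.

### 3.1. Reduction to one variable

Write $x=(x',x_4)$, $x_4=r\cos\theta$, $s=\cos^2\theta$ and $t=1-s$. Primes on functions denote $d/ds$. For $k\in C^\infty[0,1]$ put
$$K=k+2stk',\qquad U=sk-\tfrac14K,$$
$$u=r(Ue_r-k\sin\theta\cos\theta\,e_\theta)=\big((U-sk)x',\,(U+tk)x_4\big).$$
This field is one-homogeneous and smooth off the origin. In the spherical frame, $Du$ has diagonal entries
$$U,\quad \tfrac34K-sk,\quad-\tfrac14K,\quad-\tfrac14K.$$
Its only off-diagonal entry is $(Du)_{r\theta}=-U'\sin\theta\cos\theta$. In particular, $\operatorname{div}u=0$.

Define
$$\zeta=U'-k=\tfrac14\big[(8s-3)k'-2stk''\big],\qquad a=2st(k+\zeta),\qquad Y=2st\zeta'+(1-4s)\zeta .$$
Then $|Du|^2=\frac34K^2-2skK+2s^2k^2+2st(k+\zeta)^2$. Using $K'=4(sk'-\zeta)$, we get
$$N:=\tfrac12(|Du|^2)'=(k+\zeta)(Y+2s\zeta)+2t(k+2sk')(sk'-\zeta).\tag{5}$$

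For $S=\mu(s)Du$ we have $x\cdot\operatorname{div}S=\operatorname{div}(Sx)=(\mu a)'+\mu(4U-U')$. Hence (3), with $c=1$, reads
$$a\mu'+Y\mu=1.\tag{6}$$
We will find a smooth solution $(k,\mu)$ of (6) with
$$\mu>0,\qquad |Du|>0,\qquad |Du|'<0,\qquad(\mu|Du|)'<0\quad\text{on }[0,1].\tag{7}$$

This proves the theorem. Indeed, $\varphi'(|Du|)=\mu|Du|$ then defines a smooth positive function $\varphi'$, with positive derivative, on a compact subinterval of $(0,\infty)$. It extends with the required behaviour at $0$ and $\infty$, and Section 2 supplies the pressure.

### 3.2. The profile

Put $\gamma=1/100$, $w_*=\sqrt{3/8}$ and $k_*=3w_*+2w_*^2$. For small $\delta,\varepsilon>0$ define
$$g=\Big(\frac{s+\delta}{1+\delta}\Big)^\gamma,\qquad w=\frac{\varepsilon}{\varepsilon+t},\qquad k'=-4gw,\qquad k(1)=k_* .$$
Write $X=st$. Since $tw'=w(1-w)$,
$$\zeta=Zw-2sgw^2,\qquad Y=Y_1w+Y_2w^2+Y_3w^3.$$
The coefficients are smooth and independent of $\varepsilon$, with
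$$Z=3(1-2s)g+2Xg',\qquad Y_1=(3-24X)g+12X(1-2s)g'+4X^2g''.$$
At $s=1$ we have $(Z,Y_1,Y_2,Y_3)=(-3,3,4,8)$.

We will also use
$$P=(3+8X)g-8X(1-2s)g'-4X^2g'',$$
$$Q=Y_1+\tfrac83XP=\tfrac13(3-8X)^2g+(12-\tfrac{64}3X)X(1-2s)g'+(4-\tfrac{32}3X)X^2g''.$$
Since $0\le X\le\frac14$, $|sg'|\le\gamma g$ and $|s^2g''|\le\gamma g$,
$$P\ge(3-12\gamma)g>0,\qquad Q\ge(\tfrac13-16\gamma)g\ge g/6.\tag{8}$$

Let $\sigma=s/(s+\delta)$. Uniformly in $\delta$,
$$Y_1'=\big[15-20(1-\gamma)\sigma+4(1-\gamma)(2-\gamma)\sigma^2\big]g'+O(g).$$
The bracket decreases for $\sigma\in[0,1]$ and equals $3+8\gamma+4\gamma^2$ at $\sigma=1$. Therefore $(Y_1/t)'\ge\big(3\gamma/(s+\delta)-C\big)g$ on $[0,\frac12]$. Fix first $s_1$ and then $\delta\le s_1$ so small that
$$(Y_1/t)'>0\ \text{ on }[0,s_1],\qquad g(s_1)\ge20g(0).\tag{9}$$
We next choose $s_2$ close to $1$, and finally $\varepsilon$ small.

### 3.3. Near the axis

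Since $w'=w/(\varepsilon+t)$, on $[\frac12,1]$ we have
$$\frac{Y'}w=\frac{Y_1+2Y_2w+3Y_3w^2}{\varepsilon+t}+O(1),\qquad \frac{(k+\zeta)'}w=\frac{Z-4sgw}{\varepsilon+t}+O(1).$$
Thus, if $1-s_2$ and $\varepsilon$ are small, then on $[s_2,1]$
$$Y_1\ge2,\qquad Y>0,\qquad Y'>0,\qquad(k+\zeta)'<0.$$
Moreover $(k+\zeta)(1)=k_*-5<0$, while $(k+\zeta)(s_2)\to k_*$ as $\varepsilon\to0$. So $a$ has exactly one zero $s_*$ in $[s_2,1)$, and $a'(s_*)<0<a'(1)$.

We claim that $N<0$ on $[s_2,1]$. Put $\omega=\varepsilon\log(3+t/\varepsilon)$. We have $tw\le\varepsilon$ and $k-k_*=O(\omega)$. Hence (5) gives
$$\frac Nw=\big(k_*-3w-2w^2+O(\omega)\big)\big(8w^2-3+O(t)\big)+2t\big(k_*-8w+O(\omega)\big)\big(2w-1+O(t)\big).$$
The leading product satisfies
$$(k_*-3w-2w^2)(8w^2-3)=-8(w-w_*)^2(w+w_*)(3+2w+2w_*)\le-(w-w_*)^2 .$$
Also $k_*<8w_*$ and $2w_*>1$. So there is $d\in(0,\frac1{10})$ such that $(k_*-8w)(2w-1)\le-d$ whenever $|w-w_*|\le d$.

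If $|w-w_*|\ge d$, then $N/w\le-d^2+O(t+\omega)<0$. If $|w-w_*|\le d$, then $t\simeq\omega\simeq\varepsilon$, and
$$N/w\le-(w-w_*)^2+C\varepsilon|w-w_*|+C\varepsilon^2-2dt\le C'\varepsilon^2-2dt<0.$$
This proves the claim. We now fix $s_2$.

### 3.4. Away from the axis

On $[0,s_2]$, with errors measured in $C^1$,
$$k=k_*+O(\varepsilon),\qquad\zeta=O(\varepsilon),\qquad|Du|^2=\tfrac34k_*^2+O(\varepsilon),$$
$$Y=\varepsilon Y_1/t+O(\varepsilon^2),\qquad N=-\varepsilon k_*P/t+O(\varepsilon^2).$$
By (8), $N<0$ here too. Since $|Du|^2=\frac34k_*^2$ at $s=1$, it follows that $|Du|>0$ on $[0,1]$.

By (9), $Y>0$ and $Y'>0$ on $[0,s_1]$. Lemma 1 gives a smooth solution of (6) on $[0,s_2]$ with $\mu(0)=1/Y(0)$ and $\mu'<0$ on $[0,s_1]$.

The function $m=Y(0)\mu-1$ satisfies $m(0)=0$ and
$$am'+Ym=Y(0)-Y=O(\varepsilon s).$$
On $[0,s_1]$ we have $a\simeq s$ and $Y>0$, so $m=O(\varepsilon)$. Gronwall's inequality extends this bound to $[s_1,s_2]$. Thus $1/\mu=3\varepsilon g(0)+O(\varepsilon^2)$.

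On $[s_1,s_2]$, (6), (8) and (9) now give
$$a\,\big(\log(\mu|Du|)\big)'=\frac1\mu-Y+\frac{aN}{|Du|^2}=\varepsilon\Big(3g(0)-\frac Qt\Big)+O(\varepsilon^2)<0 .$$

### 3.5. Conclusion

Since $Y_1(s_2)\ge2$ and $g(0)\le1/20$, we have $Y\mu>1$ at $s_2$. Lemma 1(3) continues $\mu$ to $[s_2,1]$, with $\mu'<0$ off $s_*$. Apply Lemma 2 near $s_*$, with $m=2$ and $b=4U-U'=Y-a'$. This makes $\mu$ smooth. It preserves $N<0$, because $N$ involves only three derivatives of $k$.

On $[0,s_1]\cup[s_2,1]$, both $\mu$ and $|Du|$ have negative derivative. Together with Section 3.4, this proves (7) and Theorem A. ∎

## 4. A one-homogeneous singular flow in three dimensions

Let $\mathbb S$ be the space of trace-free symmetric $3\times3$ matrices, with coordinates
$$\eta=\xi_{33},\qquad\boldsymbol\tau=(\xi_{13},\xi_{23}),\qquad q_1=\xi_{11}-\xi_{22},\qquad q_2=2\xi_{12}.$$
Use cylindrical coordinates $(\varrho,\phi,z)$. Put $y=z/\varrho$ and $R=\sqrt{1+y^2}$, so that $\cos\theta=y/R$. Primes denote $d/dy$, and
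$$\mathcal Df=(1-y^2)f'+yf.$$

### 4.1. Kinematics and equilibrium

Call a pair $(w,\tau)$ of smooth functions of $y$ *admissible* if
$$2\tau'=\mathcal Dw,\tag{10}$$
and $y^3w$ and $y\tau$ are smooth functions of $y^{-2}$ at $y=\pm\infty$. Given such a pair, choose $A$ with $A'=w$, and set
$$\eta=yw-2A,\qquad u_0=\big(Ax_1,\ Ax_2,\ \varrho(2\tau-w+y\eta)\big).$$
Then $u_0$ is one-homogeneous, divergence-free and smooth off the origin. Its strain $e=Du_0$ satisfies
$$e_{zz}=\eta,\qquad e_{\varrho z}=\tau,\qquad e_{\varrho\varrho}-e_{\phi\phi}=-yw,\qquad\eta'=yw'-w.$$
On $y>0$, the solutions of (10) are parametrized by one free function $\Psi$:
$$w=\Psi'/y,\qquad2\tau=(1-y^2)w+3\Psi.\tag{11}$$

For a stress field
$$S=B\,e_z\otimes e_z+T(e_\varrho\otimes e_z+e_z\otimes e_\varrho)+\tfrac12\Sigma(e_\varrho\otimes e_\varrho-e_\phi\otimes e_\phi)$$
with coefficients depending on $y$,
$$x\cdot\operatorname{div}S=yB'+\mathcal DT+\Sigma-\tfrac12y\Sigma' .$$
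The potential $q_1^2+q_2^2-\eta^2$ gives $\Sigma=-4yw$ and $B=-2\eta$. It therefore contributes zero to this expression.

We seek a potential of the form
$$W(\eta,\boldsymbol\tau)=\Phi_1(h)+\Phi_2(\eta),\qquad h=\eta+|\boldsymbol\tau|^2 .$$
With $\mu=\Phi_1'(h)$ and $\psi=\Phi_2'(\eta)$, its stress has $B=\mu+\psi$ and $T=\mu\tau$, up to a multiple of the identity that is absorbed in the pressure. So (3) becomes
$$a\mu'+Y\mu+y\psi'=c,\qquad a=y+(1-y^2)\tau,\qquad Y=\mathcal D\tau.\tag{12}$$
From (10) we also obtain
$$(y^2-1)h'=w-2a\tau'.\tag{13}$$

### 4.2. The velocity

We combine three solutions of (10).

**First piece.** Let $w_S=(y+R)^2/R$ and $\tau_S=y(y+R)/R$. This pair has the required form at $-\infty$, and
$$w_S-yw_S'=R^{-3},\qquad\tau_S'=1+y/R+y/R^3,\qquad\mathcal D\tau_S=1+2yR^{-3}.\tag{14}$$

**Second piece.** Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For small $\delta>0$, put $\chi_1=\chi(y/\delta^2)$ and $\chi_2=\chi((y-1)/\delta^2)$. Define
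$$w_N=2y\chi_1-2\sqrt{y^2-1}\,\chi_2,\qquad\tau_N=\tfrac12\int_0^y\mathcal Dw_N .$$
Since $\mathcal Dy=1$ and $\mathcal D\sqrt{y^2-1}=0$,
$$\tau_N'=\chi_1+y(1-y^2)\chi_1'+(y^2-1)^{3/2}\chi_2'\ge0.$$
Hence $\mathcal D\tau_N\ge0$ on $[0,1]$, and $\mathcal D\tau_N=1+O(\delta)$ on $[1,3]$. Also
$$w_N-yw_N'=-y^2(w_N/y)'\ge-2y^2\chi_1'.$$
The last expression is $O(\delta^2)$ and is supported in $[\delta^2,2\delta^2]$.

Consequently, for $y\le3$, the pair $(\hat w,\hat\tau)=(\delta w_S+w_N,\ \delta\tau_S+\tau_N)$ satisfies
$$\hat w-y\hat w'>0,\qquad(\mathcal D\hat\tau-\delta)/y>0.\tag{15}$$
The quotient is smooth at $y=0$.

**Third piece.** For $y>1$ and large $L$, put
$$\tau_L=\frac y{1+y^2/L^2},\qquad w_L=2\sqrt{y^2-1}\int_y^\infty\frac{\tau_L'(\sigma)}{(\sigma^2-1)^{3/2}}\,d\sigma.\tag{16}$$
This pair solves (10) and has the required form at $+\infty$.

**Gluing.** As $\delta\to0$ and $L\to\infty$, both $(\hat w,\hat\tau)$ and $(w_L,\tau_L)$ converge smoothly on $[2,5]$ to $(2y-2\sqrt{y^2-1},\,y)$. For this limit,
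$$w-yw'=2/\sqrt{y^2-1},\qquad\mathcal D\tau=1.$$
Interpolate the two functions $\Psi$ in (11) with a fixed cutoff on $[2,3]$, and again call the resulting admissible pair $(\hat w,\hat\tau)$.

Fix $\delta$ small. Then, uniformly for large $L$:

* (15) holds for $y\le5$;
* $\hat w-y\hat w'>\frac12$ on $[2,4]$;
* $\mathcal D\hat\tau\ge\frac12\ge2\delta$ on $[2,5]$.

Finally set
$$(w,\tau)=\varepsilon(\hat w,\hat\tau),\qquad\varepsilon=\frac2{L^2-1},\qquad c=\varepsilon\delta .$$
For large $L$ we have
$$\max\tau^2=\varepsilon^2L^2/4<\varepsilon<\eta(2)-\eta(4).\tag{17}$$
For $y\ge3$, writing $Z=y^2/L^2$,
$$a=(1+\varepsilon)y\frac{1-Z}{1+Z},\qquad Y=\varepsilon\frac{1-Z+2L^2Z^2}{(1+Z)^2}>0,\qquad\frac{dY}{dZ}=\varepsilon\frac{4y^2-3+Z}{(1+Z)^3}>0.\tag{18}$$

**Claim.** The function $h=\eta+\tau^2$ has strictly negative derivative with respect to $\cos\theta$ on $[-1,1]$.

For $y\le5$ this follows from (14) and (15), since the term $\tau^2$ carries the factor $\varepsilon^2$.

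For $y\ge L$ we have $w<0\le a\tau'$, so (13) gives $h'<0$. Moreover $y^3h'\to-2(1+\varepsilon)\varepsilon L^2<0$ as $y\to\infty$.

For $3\le y<L$, note that $\tau$ is increasing and concave on $[y,L]$, and decreasing beyond $L$. Hence (16) gives
$$w<2\tau'\Big(y-L\sqrt{\frac{y^2-1}{L^2-1}}\Big)\le2\tau'\Big(y-\frac{L(y^2-1)}{L^2-1}\Big)\le2a\tau'.$$
The last step uses $\tau\le\tau(L)=L/(L^2-1)$. By (13), the claim follows.

### 4.3. The stress

Choose a smooth nonincreasing function $\vartheta$ with $\vartheta=1$ for $y\le2$, $0<\vartheta<1$ on $(2,4)$, and $\vartheta=0$ for $y\ge4$. Define $\psi$ by
$$\psi'=-\vartheta\,(Y-c)/y,\qquad\psi=0\ \text{ for }y\ge4.$$
By (15), $\psi'<0$ for $y<4$.

Put $\mu=1$ for $y\le2$. On $[2,5]$, equation (12) for $m=1-\mu$ becomes
$$am'+Ym=(1-\vartheta)(Y-c).$$
Here $a\simeq1$ and $Y\simeq Y-c\simeq\varepsilon$. Since $1-\vartheta$ is nondecreasing, $0\le m\le C\varepsilon(1-\vartheta)$. Therefore $m'>0$ on $(2,5]$ for large $L$.

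By (18), Lemma 1(3) applies on $5\le y\le\infty$ in the variable $-y^{-2}$, with node at $y=L$. We then apply Lemma 2 near $L$, with $k=\Psi$, order one, and $b=Y-a'=3y\tau-1$. The claim and the strict inequalities in (17) persist.

We now have a smooth solution of (12). The function $\mu$ is positive, and its derivative in $\cos\theta$ is negative for $2<y\le\infty$.

### 4.4. The potential

For large $L$ and $y\ge5$, we have $\eta\le h\le h(5)<\eta(4)$. Fix such an $L$. We may then define smooth functions $\Phi_1,\Phi_2$ on $\mathbb R$ with $\Phi_1'(h)=\mu$ and $\Phi_2'(\eta)=\psi$, such that:

* $\Phi_1'>0$ everywhere, $\Phi_1''>0$ below $h(2)$, and $\Phi_1'=1$ above $h(2)$;
* $\Phi_2'=0$ below $\eta(4)$, $\Phi_2''>0$ above $\eta(4)$, and $\Phi_2''=2$ above $\eta(0)$.

The last equality follows from (14). The Hessian of $W$ is
$$\Phi_1''\,dh^2+\Phi_2''\,d\eta^2+2\Phi_1'\,|d\boldsymbol\tau|^2.$$
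It is positive definite unless both $h\ge h(2)$ and $\eta\le\eta(4)$, and these inequalities force $|\boldsymbol\tau|^2\ge\eta(2)-\eta(4)$. By (17), the Hessian is positive definite on the slab $\{|\boldsymbol\tau|^2<\varepsilon\}$, which contains the range of $Du_0$.

View $\mathbb S$ inside $\mathbb R^{n\times n}$ as an upper-left block. Decompose $\xi=\xi^0+\xi^\perp$ orthogonally, with $\xi^0\in\mathbb S$. Use the coordinates $q_1$ and $\hat\xi=(\eta,\boldsymbol\tau,q_2,\xi^\perp)$. Choose $d>0$ and a positive definite form
$$\mathcal Q=c_1|\boldsymbol\tau|^2+c_2(\eta^2+q_2^2+|\xi^\perp|^2)$$
such that $\mathcal Q<1$ on the range of $Du_0$, and $\{\mathcal Q\le1+d\}$ lies in the slab. For small $\kappa\in(0,\frac14)$, the function
$$G_0(\hat\xi)=W/\kappa-\eta^2+q_2^2+|\xi^\perp|^2$$
has positive definite Hessian on this ellipsoid.

Let $\chi_0$ be a compactly supported cutoff equal to $1$ on $[0,1+d]$. Let $\Theta$ be smooth and convex, zero on $[0,1]$, affine near infinity, and with $\Theta'>0$ on $(1,\infty)$. For large $M$,
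$$G=\chi_0(\mathcal Q)G_0+M\Theta(\mathcal Q)$$
is uniformly convex. Outside a compact set it is a quadratic form plus a constant.

By Section 2, **$u_0$ solves (1) for $F_0=q_1^2+G(\hat\xi)$**, with pressure $c_0\log r+\pi_0$, where $c_0=c/\kappa$.

## 5. Proofs of Theorems B and C

All fields in this section are equivariant under the reflections $x_1\mapsto-x_1$ and $x_2\mapsto-x_2$. Let $\mathbb C=\nabla^2F_0(Du_0)$, acting on trace-free parts. For one-homogeneous $v$ and zero-homogeneous $\pi$, define
$$\mathcal L(v,\pi)=\big(\operatorname{div}(\mathbb C\,Dv)-\nabla\pi,\ \operatorname{div}v\big)\big|_{S^2}.$$

The principal symbol of $\mathcal L$ is that of a coercive Stokes system, so $\mathcal L$ is elliptic in the sense of Douglis and Nirenberg. We use the standard consequence of ellipticity on a compact manifold ([ADN], [H, §19.5]): the operator
$$\mathcal L:C^{2,1/2}\times C^{1,1/2}\to C^{0,1/2}\times C^{1,1/2}$$
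is Fredholm, and its range is the annihilator of the smooth solutions of the adjoint system.

Let $\mathcal V$ be the space of smooth compactly supported functions of $\hat\xi$ that are even in each of $\tau_1,\tau_2,q_2,\xi^\perp$.

### 5.1. Varying the potential removes the cokernel

**Lemma 3.** There are $G_1,\dots,G_J\in\mathcal V$ such that the pairs $(\operatorname{div}\nabla G_j(Du_0),0)$ span a complement of the range of $\mathcal L$.

*Proof.* Suppose that a smooth pair $(V,\varpi)$ annihilates the range of $\mathcal L$ and all the pairs arising from $\mathcal V$. We must show that it vanishes.

Extend $V$ and $\varpi$ with homogeneities $-2$ and $-3$. The divergence of a $(-2)$-homogeneous field has integral zero over $S^2$. Integration by parts therefore gives
$$\operatorname{div}(\mathbb C\,DV)=\nabla\varpi,\qquad\operatorname{div}V=0,\tag{19}$$
and
$$\int_{S^2}\nabla f(\Gamma)\cdot(DV)e_z=0\quad\text{for all }f\in C_c^\infty(\mathbb R^3),\tag{20}$$
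where $\Gamma=(Du_0)e_z=\tau e_\varrho+\eta e_z$. No evenness of $f$ is needed in (20), since we can average over the reflections.

*Step 1: a tangency condition.* On the open southern hemisphere, $\Gamma$ is an embedding. Indeed, $\eta$ is strictly monotone there, $\tau<0$ away from the pole, and $|\tau|\simeq\sin\theta$ near the pole. No other point of $S^2$ maps into this surface, because $h$ is strictly monotone.

We can therefore prescribe $f$ and its normal derivative independently on compact parts of the surface. By (20),
$$(DV)e_z=d\Gamma(X)$$
for a divergence-free tangent field $X$ on the hemisphere. Put $\eta^*=(DV)_{zz}$ and $\tau^*=(DV)_{\varrho z}$. Then $\eta^*=\eta'\,dy(X)$ and $\tau^*=\tau'\,dy(X)$, so (14) gives
$$\tau^*=-(R^3+yR^2+y)\,\eta^*\qquad(y<0).\tag{21}$$

Both (19) and (21) hold for each Fourier mode $e^{im\phi}$ of the cylindrical components. By symmetry, only even $m$ occur. By conjugation, we may take $m\ge0$.

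*Step 2: the mode $m=0$.* The flux of $X$ through each circle of latitude is zero. So this mode has $\eta^*=0$, and its component $V_z$ is independent of $z$. Being $(-2)$-homogeneous and smooth on the negative axis, $V_z$ vanishes. Incompressibility then gives $V_\varrho=0$, and reflection symmetry gives $V_\phi=0$.

*Step 3: the modes $m\ge2$.* For $z<0$, the form $\kappa\mathbb C$ is the Hessian of
$$|\boldsymbol\tau|^2+\eta^2+\kappa(q_1^2+q_2^2-\eta^2).$$
Let the subscript $H$ denote horizontal components and derivatives. After a change of pressure, (19) becomes
$$(4\kappa\Delta_H+\partial_z^2)V_H=\nabla_H\Pi,\qquad\big(\Delta_H+(2-4\kappa)\partial_z^2\big)V_z=\partial_z\Pi,\qquad\operatorname{div}V=0.$$
It follows that $\Delta^2V_z=0$ and $(4\kappa\Delta_H+\partial_z^2)\operatorname{curl}V_H=0$.

The harmonic functions of a given degree and Fourier mode that are smooth on the negative axis form a space of dimension one. So $V_z$ ranges over a space of dimension at most two, and $\operatorname{curl}V_H$ over a space of dimension at most one. If both vanish, then $\partial_z^3V_H=0$, and homogeneity and smoothness force $V_H=0$. The solution space thus has dimension at most three.

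Let $P_0=(y+R)^me^{im\phi}$, which is harmonic and smooth for $z<0$, and let $P_j=\partial_z^jP_0$. The three-parameter family
$$V=(\nabla_H\partial_z\Phi+\nabla_H^\perp\Xi,\ -\Delta_H\Phi),$$
$$\Phi=(b_1-b_2)P_0+b_2zP_1,\qquad\Xi=b_3P_1(x_1,x_2,2\sqrt\kappa\,z)$$
consists of solutions and has dimension three. It therefore contains all solutions.

Set $\varrho=1$ in (21). The coefficient of $b_3$ is an algebraic function of $y$ branched at $\pm i/(2\sqrt\kappa)\ne\pm i$. All other terms are rational in $y$ and $R$. Hence $b_3=0$, and
$$\eta^*=b_1P_3+b_2zP_4,\qquad\tau^*=\partial_\varrho(b_1P_2+b_2zP_3).$$
At $z=0$, omitting the factor $e^{im\phi}$,
$$P_2=m^2\varrho^{-2},\qquad P_3=m(m^2-1)\varrho^{-3},\qquad P_4=m^2(m^2-4)\varrho^{-4}.$$
Letting $z\to0$ in (21) gives $b_1(m^2-2m-1)=0$, so $b_1=0$. Dividing (21) by $z$ and letting $z\to0$ then gives $b_2(m^3-3m^2-4m+3)=0$. Since $m$ is even, $b_2=0$.

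*Step 4: continuation.* We have shown that $V=0$ for $z<0$. Hence $\varpi=0$ there too. Each Fourier mode of (19) solves a regular linear ODE system on $0<\theta<\pi$. Indeed, incompressibility determines $\partial_\theta V_\theta$, and the momentum equations determine $\partial_\theta^2V_r$, $\partial_\theta^2V_\phi$ and $\partial_\theta\varpi$ because $\mathbb C>0$. ODE uniqueness gives $(V,\varpi)=0$ everywhere. ∎

### 5.2. A homogeneous potential

For small $t\in\mathbb R^J$, put $G^t=G+\sum t_jG_j$ and
$$\widetilde G^t(\sigma,\hat\xi)=\sigma^2G^t(\hat\xi/\sigma).$$
This function is two-homogeneous. It is smooth off the origin, because $G^t$ is a quadratic form plus a constant near infinity. For $\gamma>0$ define
$$H=q_1^2+(p-1)\widetilde G^t(\gamma q_1,\hat\xi),\qquad F_{\gamma,t}=\frac{2}{p(p-1)\gamma^2}\,(\gamma^2H)^{p/2}.$$

The Hessian of $H$ is $\operatorname{diag}\big(2,(p-1)\nabla^2G^t\big)+O(\gamma)$, so it is uniformly positive for small $\gamma$ and $t$. Two-homogeneity and the Cauchy–Schwarz inequality give $\nabla H\otimes\nabla H\le2H\nabla^2H$. Hence, for every $p>1$,
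$$\nabla^2F_{\gamma,t}(\xi)\simeq|\xi|^{p-2}\,\mathrm{Id},\tag{22}$$
with constants depending on $\gamma$.

Let $E=\operatorname{diag}(\frac12,-\frac12,0)$. Then $q_1(E)=1$, $\hat E=0$ and $\nabla q_1=2E$. Taylor expansion gives
$$F_{\gamma,t}(E/\gamma+e)=\frac2{p(p-1)\gamma^2}+\frac{2q_1(e)}{(p-1)\gamma}+\mathcal F(\gamma,t,e).$$
Here $\mathcal F$ is smooth up to $\gamma=0$ for bounded $e$, and $\mathcal F(0,t,e)=q_1^2+G^t(\hat e)$.

### 5.3. Proof of Theorem B

Put $\beta=(p-1)\gamma^2$. We look for a solution
$$u=r^{-\gamma^2}(Ex/\gamma+v),\qquad\pi=r^{-\beta}(\tilde\pi-c_0/\beta),$$
with $v$ one-homogeneous and $\tilde\pi$ zero-homogeneous. Then $Du=r^{-\gamma^2}(E/\gamma+e)$, where
$$e=Dv-r^{-2}\operatorname{sym}\big((\gamma Ex+\gamma^2v)\otimes x\big).$$
With $S=\nabla_e\mathcal F(\gamma,t,e^0)$, system (1) for $F_{\gamma,t}$ is equivalent, off the origin, to the following equations on $S^2$:
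$$\operatorname{div}S-\nabla\tilde\pi-c_0x-4\gamma Ex-\beta(Sx-\tilde\pi x)=0,\qquad\operatorname{tr}e=0.\tag{23}$$

These equations depend smoothly on $(\gamma,t,v,\tilde\pi)$, including at $\gamma=0$. They are solved by $(0,0,u_0,\pi_0)$. By Lemma 3, the derivative with respect to $(t,v,\tilde\pi)$ at this point is onto, and its kernel is finite-dimensional. The implicit function theorem gives a nearby solution for every small $\gamma>0$.

Fix such a $\gamma$. Then $|Du|\simeq r^{-\gamma^2}$, and $|Du|\ge2$ on $B_1$. For small $\gamma$ we have $u\in W^{1,p}(B_1)$ and $\pi\in L^{p'}(B_1)$. The stress and pressure are $O(r^{-\beta})$ with $\beta<1$, so the equations hold weakly across the origin.

Since $F_{\gamma,t}$ is even in $\xi^\perp$, its gradient maps $\mathbb S$ into $\mathbb S$. Adding variables and zero components therefore gives a solution in every dimension $n\ge3$.

It remains to smooth the potential at $0$. Set
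$$F=F_{\gamma,t}+\chi\,(F_{\gamma,t}*\rho-F_{\gamma,t}).$$
Here $\chi$ is a radial cutoff, equal to $1$ near $0$ and supported in $\{|\xi|<1\}$, and $\rho$ is a radial mollifier. If $\rho$ is sufficiently concentrated, then $F$ is smooth and even, with positive definite Hessian. By (22), it satisfies the required bounds. It equals $F_{\gamma,t}$ near all values of $Du$ on $B_1$. This proves Theorem B with $\alpha=\gamma^2$. ∎

### 5.4. Proof of Theorem C

Take $n=3$ and $p=2$, so that $\beta=\gamma^2$. At the solution just found, the derivative of (23) is still onto if $\gamma$ is small. For small $\lambda>0$ we can therefore solve (23) with its second equation replaced by
$$\operatorname{tr}e=-\lambda(\tilde\pi-c_0/\beta).$$
This says that $\pi=-\lambda^{-1}\operatorname{div}u$. Smooth $F_{\gamma,t}$ at $0$ as above. Then $u$ solves the Euler–Lagrange system of $\int\widetilde F(Du)$, where
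$$\widetilde F(\xi)=F(\xi^0)+\frac{(\operatorname{tr}\xi)^2}{2\lambda}.$$
This function is smooth and uniformly convex on symmetric matrices, with bounded Hessian.

For small $\lambda'>0$, the function
$$f(\xi)=\widetilde F(\operatorname{sym}\xi)+\lambda'\big((\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)\big)$$
is uniformly convex on $\mathbb R^{3\times3}$, because $-\operatorname{tr}(\xi^2)=|\operatorname{skew}\xi|^2-|\operatorname{sym}\xi|^2$. The added term is a null Lagrangian. By convexity, $u$ is a local minimizer of both integrals. ∎

## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

[BD] L. Behn, L. Diening, Global regularity for nonlinear systems with symmetric gradients, arXiv:2310.17310.

[CGPS] A. Cianchi, F. Giannetti, A. Passarelli di Napoli, C. Scheven, Fractional higher differentiability of solutions to strongly nonlinear Stokes systems, arXiv:2511.22675.

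[DK] L. Diening, P. Kaplický, $L^q$ theory for a generalized Stokes system, *Manuscripta Math.* 141 (2013).

[DKS] L. Diening, P. Kaplický, S. Schwarzacher, Campanato estimates for the generalized Stokes system, *Ann. Mat. Pura Appl.* 193 (2014); arXiv:1211.3893.

[DSV] L. Diening, B. Stroffolini, A. Verde, Everywhere regularity of functionals with $\varphi$-growth, *Manuscripta Math.* 129 (2009).

[FS] M. Fuchs, G. Seregin, *Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids*, Lecture Notes in Math. 1749, Springer, 2000.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators III*, Springer, 1985.

[HLS] W. Hao, S. Leonardi, M. Steinhauer, Examples of discontinuous, divergence-free solutions to elliptic variational problems, *Comment. Math. Univ. Carolin.* 36 (1995).

[KMS] P. Kaplický, J. Málek, J. Stará, $C^{1,\alpha}$-solutions to a class of nonlinear fluids in two dimensions: stationary Dirichlet problem, *Zap. Nauchn. Sem. POMI* 259 (1999).

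[MS] C. Mooney, O. Savin, Some singular minimizers in low dimensions in the calculus of variations, *Arch. Ration. Mech. Anal.* 221 (2016); arXiv:1503.00671.

[MZZ] L. Ma, Z. Zhang, F. Zhou, Nonlinear potential estimates for generalized Stokes system, arXiv:2108.03796.

[N] J. Nečas, Example of an irregular solution to a nonlinear elliptic system with analytic coefficients and conditions for regularity, in *Theory of Nonlinear Operators*, Akademie-Verlag, 1977.

[SY] V. Šverák, X. Yan, Non-Lipschitz minimizers of smooth uniformly convex functionals, *Proc. Natl. Acad. Sci. USA* 99 (2002).

[U] K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, *Acta Math.* 138 (1977).
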